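\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\setenumerate[1]{label={\arabic*.}}
\usepackage[hidelinks]{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{theo2}[prop]{Classification Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{question}{Questions}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Ch{\widehat{\mathbb C}}
\newcommand\Rh{\widehat{\mathbb R}}
\newcommand\G{\mathcal G}
\newcommand\inv{^{-1}}

\title[Invariant analytic curves of rational maps]
{Classification of the real analytic invariant curves of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
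We classify the compact real analytic curves invariant under a rational map, a problem that goes back to Fatou. Such a curve lies in the Fatou set, or is piecewise straight for a Latt\`es map, or is algebraic. For a Jordan curve of the last kind, an iterate of the map factors as $A\circ B$, where $B\circ A$ is real and the curve is the image of the real line under $A$. We then give some applications. An analytic Jordan curve that meets the Julia set and is mapped homeomorphically onto itself is a circle, which answers a question of Eremenko. We also obtain antiholomorphic square roots of iterates, the smallest degree of a non-circular example, and a finiteness theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A holomorphic map that preserves a real analytic curve commutes, near that curve, with the Schwarz reflection in it. Invariant curves therefore belong both to holomorphic and to antiholomorphic dynamics. For a parabolic germ, Godin and Rousseau \cite{GR} showed how the \'Ecalle--Voronin modulus detects an invariant analytic curve, an antiholomorphic root, or an antiholomorphic element of the centralizer. These properties are linked. For instance, an antiholomorphic parabolic germ preserves a curve exactly when its second iterate also has a holomorphic square root \cite[\S7.3]{GR}.

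The local examples depend on arbitrary functions. Globally defined maps are expected to be far more rigid, and Inou and Mukherjee \cite{IM} confirmed this for the parabolic germs of unicritical polynomials and anti-polynomials. Here we consider the global problem for an arbitrary rational map $f$ of degree $d\geq2$, and we answer the following.

\begin{question}\null\hfill
\begin{enumerate}
\item \textit{(Fatou's Problem)} Which compact real analytic curves are invariant under $f$? Must such a curve be algebraic if it meets the Julia set?
\item \textit{(Eremenko's Question)} Can an analytic Jordan curve other than a circle meet the Julia set and be mapped homeomorphically onto itself? In particular, is there an analytic \emph{degenerate Herman ring} other than a circle, that is, a curve in the Julia set on which $f$ is conjugate to an irrational rotation?
\item \textit{(Roots and Centralizer)} Does the reflection in an invariant Jordan curve come from an antiholomorphic map of the whole sphere that commutes with $f$?
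\item In which degrees can an invariant Jordan curve meeting the Julia set fail to be a circle? How many such curves can one map have?
\end{enumerate}
\end{question}

The study of invariant analytic curves was proposed by Fatou in 1920 \cite{Fa}. Azarina \cite{Az} treated Jordan curves for entire functions. For rational maps, the closest earlier result is due to Eremenko \cite{E2}. He considers an invariant analytic Jordan curve that is not mapped homeomorphically, contains a repelling fixed point, and contains neither a critical point nor a rationally neutral fixed point. He proves that the curve is algebraic or that $f$ is a Latt\`es map, and he gives transcendental Latt\`es examples. Question~2 is posed in the same paper.

Algebraic invariant curves lead to semiconjugacies between rational maps, which were analysed by Pakovich \cite{P1}. M\"uller \cite{Mu} constructed non-circular invariant Jordan curves by factoring real rational maps, and proved that this particular construction cannot give a curve mapped bijectively. If analyticity is dropped, non-circular degenerate Herman rings do exist: Yang \cite{Y} found $C^\infty$ ones, and Lim \cite{Lim} found quasicircles containing critical points. To our knowledge, the analytic case has remained open.

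Our main result is the Classification Theorem~\ref{theo:class}. Apart from Latt\`es maps, every compact invariant analytic curve that meets the Julia set is algebraic, with no assumption on the dynamics along the curve. If it is an analytic Jordan curve $\gamma$, then for some $n\geq0$ and some rational maps $A$ and $B$,
\[
f^{\circ n}=A\circ B,\qquad B\circ A\ \text{ is real},\qquad \gamma=A(\R\cup\{\infty\}).
\]
So the factorization construction accounts for all such curves. It follows that the answer to Question~2 is no. The answer to Question~3 is yes once the reflection is composed with $f^{\circ n}$: this gives an antiholomorphic square root of $f^{\circ 2n}$. For Question~4, the smallest degree of a non-Latt\`es example is~$9$.

The proof has two parts. In the first, we continue the Schwarz reflection analytically and obtain a Riemann surface with a self-map, which turns out to be a sphere. The idea of extending a local conjugacy to a Riemann surface and then uniformizing it is taken from Inou's work on polynomial-like maps \cite{I}. In the second part, we show that a non-circular invariant Jordan curve divides the measure of maximal entropy into two equal halves. Combined with an orbifold argument of Pakovich, this forces the factorization.

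Section~\ref{sec:def} contains the definitions and the known results that we use. The Riemann surface of a curve is constructed and identified in Section~\ref{sec:surface}. Curves in the Fatou set and Latt\`es maps are treated in Section~\ref{sec:special}, and Jordan curves in Section~\ref{sec:jordan}. Section~\ref{sec:class} assembles the Classification Theorem, which answers Question~1. Questions~2 to~4 are answered in Section~\ref{sec:app}.

\section{Invariant Curves of Rational Maps}\label{sec:def}

\noindent{\bf Notation.}
\begin{itemize}
\item $\Ch$ is the Riemann sphere and $\Rh=\R\cup\{\infty\}$. A \emph{circle} is a M\"obius image of $\Rh$.
\item $\sigma(z)=\overline z$. For a holomorphic map $P$ we put $\overline P=\sigma\circ P\circ\sigma$, and $P$ is \emph{real} if $\overline P=P$.
\item An \emph{anti-rational} map is a map $P\circ\sigma$ with $P$ rational.
\item $f$ is a rational map of degree $d\geq 2$, with Julia set $J(f)$ and local degree $\deg_zf$ at $z$.
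\end{itemize}

\subsection{Analytic Curves}

\begin{deff}
An \emph{analytic curve} is a set $\gamma=\eta([0,1])$, where $\eta$ is a non-constant real analytic map from a neighbourhood of $[0,1]$ in $\R$ to $\Ch$. It is an \emph{analytic Jordan curve} if $\eta$ can be chosen to induce an injective immersion of $\R/\Z$. It is \emph{invariant} if $f(\gamma)\subset\gamma$.
\end{deff}

An analytic curve may thus be an arc, and it may have cusps and self-intersections. Compactness is essential. At a repelling fixed point with real multiplier, the Poincar\'e function sends every line through the origin to an invariant curve.

\begin{deff}
A rational map \emph{embeds $\Rh$} if it is injective on $\Rh$ and has no critical point there.
\end{deff}

\subsection{Known Results}

The map $f$ is a \emph{Latt\`es map} if $f\circ\theta=\theta\circ L$ for a holomorphic self-map $L$ of a complex torus and a non-constant meromorphic function $\theta$ on that torus. We need the following facts from \cite{Mi}.

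For a Latt\`es map, $J(f)=\Ch$ and every cycle is repelling. Moreover,
\begin{equation}\label{eq:lattes}
f(\Theta(u))=\Theta(au+b),\qquad |a|>1,
\end{equation}
where $\Theta\colon\C\to\Ch$ is the quotient by a cocompact discrete group of orientation-preserving isometries. Conversely, $f$ is a Latt\`es map if there is a function $\nu\colon\Ch\to\Z_{\geq1}$, equal to $1$ outside a finite set, such that $\nu(f(z))=\nu(z)\deg_zf$ for all $z$.

\begin{theo}[Eremenko \cite{E1}; see also Buff--Epstein \cite{BE}]\label{theo:EBE}
Let $h$ be a rational map of degree at least $2$, and $E$ a finite set with $h\inv(E)=E$. Let $A$ be meromorphic on $\Ch\setminus E$, with $A\circ h=f\circ A$. If $A$ has an essential singularity, then $f$ is a Latt\`es map.
\end{theo}

For a non-constant rational map $P$ and a measure $\mu$ without atoms, let
\[
P^*\mu(X)=\int \#\bigl(P\inv(y)\cap X\bigr)\,d\mu(y).
\]

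\begin{theo}[\cite{FLM}, \cite{Ly}]\label{theo:mme}
There is a unique probability measure $\mu_f$ without atoms such that $f^*\mu_f=d\,\mu_f$. It is invariant and ergodic, and its support is $J(f)$.
\end{theo}

By uniqueness, $\mu_h$ is invariant under $\sigma$ when $h$ is real. Also, if $h$ and $k$ are rational maps of degree at least $2$ and $P$ is a non-constant rational map with $P\circ h=k\circ P$, then
\begin{equation}\label{eq:pull}
P^*\mu_k=(\deg P)\,\mu_h,\qquad\text{and hence}\qquad P\inv(J(k))=J(h).
\end{equation}

\section{The Riemann Surface of an Invariant Curve}\label{sec:surface}

In this section $\gamma=\eta([0,1])$ is an invariant analytic curve of $f$.

\subsection{Construction}
Let $\G$ be the set of irreducible germs of one-dimensional analytic sets in $\Ch\times\Ch$, at all points. Each germ has an injective holomorphic parametrization by $(\C,0)$, unique up to a change of parameter. With these parametrizations as charts, each connected component of $\G$ is a Riemann surface. A non-constant holomorphic map from a Riemann surface to $\Ch\times\Ch$ lifts holomorphically to $\G$, by sending a point to the image of the germ at that point.

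The finite map
\[
(z,w)\mapsto\bigl(f(z),\overline f(w)\bigr)
\]
induces a holomorphic map $h\colon\G\to\G$ with finite fibres. The map $(z,w)\mapsto(\overline w,\overline z)$ induces an antiholomorphic involution $s$ of $\G$, which commutes with $h$. Let $A\colon\G\to\Ch$ be the first coordinate of the base point of a germ. The second coordinate is then $\sigma\circ A\circ s$, and
\begin{equation}\label{eq:semi}
A\circ h=f\circ A.
\end{equation}

Extend $\eta$ holomorphically to a complex neighbourhood of $[0,1]$, and let $\widetilde\eta$ be the lift to $\G$ of $t\mapsto(\eta(t),\overline\eta(t))$.

\begin{deff}
Put $\Gamma=\widetilde\eta([0,1])$. The \emph{surface of $\gamma$} is the connected component $S$ of $\G$ that contains $\Gamma$.
\end{deff}

The set $\Gamma$ is compact, connected and infinite. It is fixed pointwise by $s$, and $A(\Gamma)=\gamma$. In particular, $s(S)=S$ and $A$ is non-constant on $S$. If $\gamma$ is an analytic Jordan curve, then $A\circ\widetilde\eta=\eta$ shows that $\Gamma$ is a Jordan curve on which $A$ is injective and has no critical point.

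\begin{lem}\label{lem:inv}
We have $h(\Gamma)\subset\Gamma$, and therefore $h(S)\subset S$.
\end{lem}
\begin{proof}
Fix $t\in[0,1]$, and let $t_j\to t$ in $[0,1]\setminus\{t\}$. Choose $t_j'\in[0,1]$ with $f(\eta(t_j))=\eta(t_j')$. After extraction, $t_j'$ tends to some $t'$. The germs $h(\widetilde\eta(t))$ and $\widetilde\eta(t')$ have the same base point, and both contain the points $(\eta(t'_j),\overline{\eta(t'_j)})$ for large $j$. These points tend to the base point. They differ from it for large $j$, because $f\circ\eta$ is analytic and non-constant. Both germs are irreducible, so they are equal.
\end{proof}

\subsection{Uniformization}

\begin{prop}\label{prop:alg}
Suppose that $\gamma$ meets $J(f)$ and that $f$ is not a Latt\`es map. Then $S$ is a sphere. In a suitable coordinate $x$ on $S$, the maps $A$ and $h$ are rational, $h$ is real of degree $d$, $\Gamma\subset\Rh$, and
\begin{equation}\label{eq:birational}
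\C(A,\overline A)=\C(x).
\end{equation}
If $\gamma$ is an analytic Jordan curve, then $A$ embeds $\Rh$ and $A(\Rh)=\gamma$.
\end{prop}
\begin{proof}
We first show that $S$ has no complete conformal metric for which $h$ is $1$-Lipschitz. Suppose there is one. The closed $1$-neighbourhood $N$ of $\Gamma$ is compact, and $h(N)\subset N$ by Lemma~\ref{lem:inv}. Hence the maps $f^{\circ n}\circ A=A\circ h^{\circ n}$ are equicontinuous on $N$. Since $A$ is open, the iterates of $f$ are equicontinuous at every point of a neighbourhood of $\gamma$. This contradicts $\gamma\cap J(f)\neq\emptyset$.

By the Schwarz--Pick lemma, $S$ is therefore not hyperbolic. It is not a torus either, since \eqref{eq:semi} would then make $f$ a Latt\`es map.

Suppose that $S$ is $\C$ or $\C^*$. The fibres of $h$ are finite, so by Picard's theorem $h$ is a polynomial in the first case and a monomial in the second. Assume that it has degree one. On $\C$ we have $h(x)=ax+b$, and $|a|\leq1$ because $h(\Gamma)\subset\Gamma$. On $\C^*$ we have $h(x)=cx^{\pm1}$. Then $h$ is $1$-Lipschitz for $|dx|$ or for $|dx/x|$, which has been excluded. So $\deg h\geq2$, and Theorem~\ref{theo:EBE} shows that $A$ is rational.

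The involution $s$ extends to the punctures, so $\sigma\circ A\circ s$ is rational as well. The pair $(A,\sigma\circ A\circ s)$ then lifts to a holomorphic map $\Ch\to\G$ that extends the inclusion of $S$. Its image is connected and contains the component $S$, so it equals $S$. This is impossible, as $S$ is not compact.

Thus $S$ is a sphere. The involution $s$ has fixed points, so we may choose the coordinate $x$ with $s=\sigma$. Then $h$ is real and $\Gamma\subset\Rh$, and $\deg h=d$ by \eqref{eq:semi}. Distinct points of $S$ are distinct germs, so $(A,\overline A)$ is the normalization of an algebraic curve. This gives \eqref{eq:birational}. Finally, if $\Gamma$ is a Jordan curve, it must be all of $\Rh$.
\end{proof}

\section{The Fatou Set and Latt\`es Maps}\label{sec:special}

We now treat the two cases left aside in Proposition~\ref{prop:alg}.

\subsection{Curves in the Fatou Set}

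\begin{prop}\label{prop:fatou}
Let $\gamma$ be an invariant analytic curve disjoint from $J(f)$. Then one of the following holds.
\begin{enumerate}
\item $\gamma$ is a level curve of the linearizing coordinate of a Siegel disk or a Herman ring.
\item $\gamma$ lies in the immediate basin of an attracting fixed point. For large $n$, the set $f^{\circ n}(\gamma)$ is a straight segment containing $0$ in the Koenigs or B\"ottcher coordinate.
\end{enumerate}
If $f(\gamma)=\gamma$, the first case holds.
\end{prop}
\begin{proof}
The curve lies in one Fatou component $U$, which is invariant. It is not a parabolic basin, since the orbits in $\gamma$ stay in a compact subset of $U$. If $U$ is a rotation domain, then $\gamma$ is a union of orbit closures, hence of level curves and possibly the centre. It is connected, infinite and has empty interior, so it is a single level curve.

Otherwise $f^{\circ n}$ converges uniformly on $\gamma$ to an attracting fixed point $p$, and so $f(\gamma)\neq\gamma$. The intersection of the nested continua $h^{\circ n}(\Gamma)$ is connected and lies in $A\inv(p)$. It is thus a single point, which is an attracting fixed point of $h$. Since $h$ commutes with $s$, there is a local coordinate $t$ at this point in which $s=\sigma$ and either $h(t)=\kappa t$ with $\kappa$ real, or $h(t)=\pm t^m$ with $m\geq2$.

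Let $\psi(t)$ be the expression of $A$ in the Koenigs or B\"ottcher coordinate of $f$. Equation~\eqref{eq:semi} becomes
\[
\psi(\kappa t)=f'(p)\,\psi(t)\qquad\text{or}\qquad\psi(\pm t^m)=\psi(t)^m.
\]
Comparing power series gives $\psi(t)=ct^r$ in both cases. For large $n$, the set $h^{\circ n}(\Gamma)$ is a real interval containing $0$, so its image is a segment of $c\R$.
\end{proof}

\subsection{Curves of Latt\`es Maps}

\begin{prop}\label{prop:lattes}
Let $f$ be a Latt\`es map and $\Theta$ be as in \eqref{eq:lattes}. Every invariant analytic curve $\gamma$ is the image under $\Theta$ of finitely many straight segments, and $f$ is not injective on $\gamma$.
\end{prop}
\begin{proof}
The set $X=\Theta\inv(\gamma)$ is closed. It is invariant under a lattice of translations and is mapped into itself by $L(u)=au+b$. Take a regular analytic arc $I\subset X$ and an interior point $u_0$ of $I$. Translate $L^{\circ n}(I)$ by a lattice vector so that $L^{\circ n}(u_0)$ falls in a fixed bounded set. These arcs lie in $X$ and are magnifications of $I$ by $|a|^n$, so a subsequence accumulates on a whole straight line in $X$. By analyticity, $\eta$ has a straight lift on some interval of parameters.

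The differential $du^{12}$ descends to a meromorphic differential on $\Ch$. Its pull-back by $\eta$ is $q(t)\,dt^{12}$, with $q$ meromorphic near $[0,1]$. The quotient $q/\overline q$ is constant on the interval just found, hence everywhere. So the lifts of $\eta$ have locally constant direction outside a finite set of parameters, which proves the first claim.

The curve has finite positive length for the metric $|du|$. If $f$ were injective on $\gamma$, then $f(\gamma)\subset\gamma$ would be $|a|$ times longer than $\gamma$.
\end{proof}

\section{Factorization Along a Jordan Curve}\label{sec:jordan}

\subsection{The Measure of the Two Sides}

\begin{lem}\label{lem:half}
Let $h$ be a real rational map of degree at least $2$ whose Julia set meets $\Rh$ but is not contained in $\Rh$. Let $P$ and $k$ be rational maps such that $P\circ h=k\circ P$ and $P$ embeds $\Rh$. Then $\deg P=2j+1$ is odd, and each of the two components of $\Ch\setminus P(\Rh)$ has $\mu_k$-measure $1/2$. Each point of these components has at least $j$ preimages, counted with multiplicity, in each of the two half-planes.
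\end{lem}
\begin{proof}
The closed set $\Rh$ is forward invariant under $h$ and does not contain the support of $\mu_h$. By ergodicity, $\mu_h(\Rh)=0$. By symmetry, each half-plane has $\mu_h$-measure $1/2$. Since $P$ is injective on $\Rh$, equation~\eqref{eq:pull} gives $\mu_k(P(\Rh))=0$.

Let $D_+$ and $D_-$ be the components of $\Ch\setminus P(\Rh)$ that receive the points just above and just below $\Rh$. Take a small symmetric disk centred at a point of $J(h)\cap\Rh$. Its two open halves have the same positive $\mu_h$-measure, and $P$ maps them into $D_+$ and $D_-$. Hence
\[
0<\mu_k(D_+)<1.
\]

The number of preimages of a point in the upper half-plane $\mathbb H$ is constant on each of $D_+$ and $D_-$. It increases by one when the point crosses from $D_-$ to $D_+$. Call these numbers $j$ and $j+1$. By \eqref{eq:pull},
\[
\frac{\deg P}2=P^*\mu_k(\mathbb H)=(j+1)\,\mu_k(D_+)+j\,\mu_k(D_-)=j+\mu_k(D_+).
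\]
Therefore $\mu_k(D_+)=1/2$ and $\deg P=2j+1$. The remaining $j$ or $j+1$ preimages lie in the lower half-plane.
\end{proof}

\subsection{Primitive Semiconjugacies}
The next lemma is contained in the work of Pakovich \cite{P1}. We include the short proof.

\begin{lem}\label{lem:three}
Let $Q$ and $k$ be rational maps in the variable $y$, with $Q$ non-constant, $Q\circ k=f\circ Q$ and $\C(Q,k)=\C(y)$. If $f$ is not a Latt\`es map, then $Q$ has at most three critical values.
\end{lem}
\begin{proof}
The pair $(Q,k)$ is injective outside a finite set. So for generic $z$, the map $k$ sends $Q\inv(z)$ injectively, hence bijectively, to $Q\inv(f(z))$. Passing to the limit, $k$ sends $Q\inv(z)$ onto $Q\inv(f(z))$ for every $z$.

Let $\nu(z)$ be the least common multiple of the local degrees of $Q$ at the points of $Q\inv(z)$. For $y\in Q\inv(z)$ we have
\[
\deg_{k(y)}Q\cdot\deg_yk=\deg_zf\cdot\deg_yQ.
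\]
By the surjectivity above, $\nu(f(z))$ divides $\nu(z)\deg_zf$. In particular,
\begin{equation}\label{eq:nu}
\frac1{\nu(z)}\leq\frac{\deg_zf}{\nu(f(z))}.
\end{equation}

Put $\chi=2-\sum_z(1-1/\nu(z))$. Let $W$ be a finite set containing the critical values of $f$, the critical values of $Q$, and the images of the latter under $f$. The Riemann--Hurwitz formula gives $2-\#f\inv(W)=d\,(2-\#W)$. Hence, by \eqref{eq:nu},
\[
\chi=2-\#f\inv(W)+\sum_{z\in f\inv(W)}\frac1{\nu(z)}
\leq d\Bigl(2-\#W+\sum_{w\in W}\frac1{\nu(w)}\Bigr)=d\chi .
\]
So $\chi\geq0$. If $Q$ has at least four critical values, then also $\chi\leq0$. In that case \eqref{eq:nu} is an equality for every $z$, and $f$ is a Latt\`es map.
\end{proof}

\subsection{The Factorization}
Suppose that $f$ is not a Latt\`es map and that $\gamma$ is an invariant analytic Jordan curve meeting $J(f)$. Let $A$ and $h$ be given by Proposition~\ref{prop:alg}, and consider the fields
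\[
K_n=\C(A,h^{\circ n})\subset\C(x),\qquad n\geq0.
\]
They decrease with $n$ and contain $\C(A)$, which has finite index in $\C(x)$. So $K_n=K_{n+1}$ for some $n$.

\begin{prop}\label{prop:factor}
The degree of $A$ is odd, and $K_n=K_{n+1}$ implies $K_n=\C(A)$. If $\deg A>1$, then $h$ and $P=A$ satisfy the hypotheses of Lemma~\ref{lem:half}.
\end{prop}
\begin{proof}
We may assume that $\deg A>1$. By \eqref{eq:pull}, $J(h)=A\inv(J(f))$, so $J(h)$ meets $\Rh$. It is not contained in $\Rh$, because a generic point of $J(f)$ has $\deg A$ preimages and at most one of them is in $\Rh$. Lemma~\ref{lem:half} thus applies. It shows that $\deg A$ is odd and that both sides of $\gamma$ have $\mu_f$-measure $1/2$.

Suppose that $K_n=K_{n+1}$. By L\"uroth's theorem this field is $\C(P)$ for a rational map $P$, and we can write
\[
A=Q\circ P,\qquad h^{\circ n}=B\circ P.
\]
We must show that $\deg Q=1$.

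The function $P\circ h$ belongs to $\C(A\circ h,h^{\circ(n+1)})$, which is contained in $K_{n+1}$ by \eqref{eq:semi}. Hence $P\circ h=k\circ P$ for a rational map $k$, and then $Q\circ k=f\circ Q$. Moreover, the field $\C(A,P\circ h)$ contains $h^{\circ(n+1)}=B\circ P\circ h$, so it is equal to $K_{n+1}=\C(P)$. In the variable $y=P(x)$, this says that $\C(Q,k)=\C(y)$. By Lemma~\ref{lem:three}, $Q$ has at most three critical values. Therefore one of the two components of $\Ch\setminus\gamma$, say $D$, contains at most one of them.

Since $A$ embeds $\Rh$, so does $P$. Thus $\gamma'=P(\Rh)$ is an analytic Jordan curve, and $Q$ maps a neighbourhood of $\gamma'$ biholomorphically onto a neighbourhood of $\gamma$. In particular, $\gamma'$ is both open and closed in $Q\inv(\gamma)$.

Let $D'$ be the component of $Q\inv(D)$ that contains a one-sided collar of $\gamma'$. It is a branched cover of the disk $D$ with at most one critical value, so it is simply connected. Its boundary is therefore connected. This boundary lies in $Q\inv(\gamma)$ and contains $\gamma'$, so it is equal to $\gamma'$. It follows that $D'$ is one of the two sides of $\gamma'$, and that $Q\colon D'\to D$ has degree one.

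We now compute $\mu_k(D')$ in two ways. Lemma~\ref{lem:half} applied to $P$ gives $\mu_k(D')=1/2$. Equation~\eqref{eq:pull} applied to $Q$ gives
\[
\mu_k(D')=\frac{\mu_f(D)}{\deg Q}=\frac1{2\deg Q}.
\]
Hence $\deg Q=1$.
\end{proof}

\section{Classification of the Invariant Curves}\label{sec:class}

\subsection{The Main Theorem}

\begin{theo2}\label{theo:class}
Let $f$ be a rational map of degree at least $2$, and let $\gamma$ be an analytic curve with $f(\gamma)\subset\gamma$. Exactly one of the following holds.
\begin{enumerate}
\item The curve lies in the Fatou set. It is a level curve of a rotation domain, or it is attracted to a fixed point and some image $f^{\circ n}(\gamma)$ is a straight segment in the Koenigs or B\"ottcher coordinate.
\item The map $f$ is a Latt\`es map, and $\gamma$ is the image under $\Theta$ of finitely many straight segments.
\item The map $f$ is not a Latt\`es map, $\gamma$ meets $J(f)$, and there are a real rational map $h$ and a rational map $A$ with
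\[
f\circ A=A\circ h,\qquad \gamma\subset A(\Rh),\qquad \C(A,\overline A)=\C(x).
\]
In particular, $\gamma$ lies on a real algebraic curve of genus zero.
\end{enumerate}
If $\gamma$ is an analytic Jordan curve in case~3, then $A$ can be chosen of odd degree, embedding $\Rh$ onto $\gamma$, and such that
\begin{equation}\label{eq:AB}
f^{\circ n}=A\circ B,\qquad h^{\circ n}=B\circ A
\end{equation}
for some $n\geq0$ and some rational map $B$.
\end{theo2}
\begin{proof}
The cases are exclusive, since a Latt\`es map has empty Fatou set. They are given by Propositions~\ref{prop:fatou}, \ref{prop:lattes} and~\ref{prop:alg}. For a Jordan curve, Proposition~\ref{prop:factor} shows that $\deg A$ is odd and that $h^{\circ n}\in\C(A)$ for some $n$. Write $h^{\circ n}=B\circ A$. Then
\[
f^{\circ n}\circ A=A\circ h^{\circ n}=A\circ B\circ A,
\]
and so $f^{\circ n}=A\circ B$.
\end{proof}

\begin{rem}
Conversely, if $A$ and $B$ are non-constant rational maps and $B\circ A$ is real, then $A(\Rh)$ is invariant under $A\circ B$. Up to iteration, the Jordan curves of case~3 are thus described by the factorizations of real rational maps whose inner factor embeds $\Rh$. We do not attempt to list all such factorizations.
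\end{rem}

\section{Applications of the Classification Theorem}\label{sec:app}

\subsection{Curves Mapped Homeomorphically}
We answer Question~2. Once \eqref{eq:AB} is known, the conclusion follows from a permutation argument due to M\"uller \cite{Mu}, which we reproduce.

\begin{theo}\label{theo:homeo}
Let $\gamma$ be an analytic Jordan curve that $f$ maps homeomorphically onto itself. Then $\gamma$ is a circle or a level curve of a Siegel disk or Herman ring. In particular, every analytic degenerate Herman ring is a circle.
\end{theo}
\begin{proof}
By Propositions~\ref{prop:fatou} and~\ref{prop:lattes}, we may assume that we are in case~3. The real map $H=h^{\circ n}=B\circ A$ is injective on $\Rh$, because $A\circ H=f^{\circ n}\circ A$. We show that $\deg A=1$.

Let $\omega\in\Rh$ be such that $H(\omega)$ is not a critical value of $H$, and put $\Omega=H\inv(H(\omega))$. The monodromy group $G$ of $H$ acts transitively on $\Omega$ and permutes the fibres of $A$ contained in $\Omega$. Complex conjugation induces an involution $\tau$ of $\Omega$ that normalizes $G$. Its only fixed point is $\omega$.

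Let $\Delta=A\inv(A(\omega))$ and $\delta\in\Delta$. Choose $g\in G$ with $g\omega=\delta$. The involution $\tau'=g\tau g\inv$ has $\delta$ as its only fixed point. The permutation $\rho=\tau'\tau$ lies in $G$ and satisfies $\tau\rho\tau=\rho\inv$. So the orbit $O$ of $\omega$ under $\rho$ is invariant under $\tau$, and hence also under $\tau'=\rho\tau$.

Since $\tau$ has exactly one fixed point in $O$, the cardinality of $O$ is odd. Therefore $\tau'$ has a fixed point in $O$, that is, $\delta=\rho^i\omega$ for some $i$. The element $\rho^i$ of $G$ sends a point of $\Delta$ into $\Delta$, so it preserves $\Delta$. Thus
\[
\overline\delta=\tau\rho^i\omega=\rho^{-i}\omega\in\Delta .
\]

We have shown that $A(\overline\delta)=A(\omega)$, that is, $\overline A(\delta)=\overline A(\omega)$. So $(A,\overline A)$ is constant on $\Delta$, which has $\deg A$ points. This holds for all but finitely many $\omega\in\Rh$, while $(A,\overline A)$ is injective outside a finite set. Hence $\deg A=1$, and $\gamma$ is a circle.
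\end{proof}

\begin{rem}
The curve must be analytic at every point. The image of the ray $e^{i\pi/4}[0,\infty]$ under $x+1/x$ is a branch of a hyperbola, closed up by a corner at $\infty$. The Chebyshev polynomial $T$ defined by $T(x+1/x)=x^9+x^{-9}$ maps this Jordan curve homeomorphically onto itself, and the curve meets $J(T)=[-2,2]$. Yang's examples \cite{Y} show that $C^\infty$ smoothness is not enough either.
\end{rem}

\subsection{Antiholomorphic Roots and the Centralizer}
The next theorem answers Question~3. It is a global counterpart of the relation between curves and roots in \cite[\S7.3]{GR}.

\begin{theo}\label{theo:root}
Suppose that $f$ is not a Latt\`es map, and let $\gamma$ be an invariant analytic Jordan curve meeting $J(f)$.
\begin{enumerate}
\item There are $n\geq0$ and an anti-rational map $R$ such that
\[
R\circ f=f\circ R,\qquad R\circ R=f^{\circ 2n},\qquad R=f^{\circ n}\ \text{ on }\gamma .
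\]
Near $\gamma$, the map $R$ is the Schwarz reflection in $\gamma$ followed by $f^{\circ n}$.
\item If $f=g\circ g$ for an anti-rational map $g$ with $g(\gamma)\subset\gamma$, then $R\circ g$ is a rational square root of $f^{\circ(2n+1)}$.
\end{enumerate}
\end{theo}
\begin{proof}
1. With the notation of \eqref{eq:AB}, put $R=A\circ\sigma\circ B$. We have
\[
B\circ f\circ A=h^{\circ(n+1)}=h\circ B\circ A,
\]
so $B\circ f=h\circ B$. Since $h$ is real, $R$ commutes with $f$, and $R\circ R=A\circ h^{\circ n}\circ B=f^{\circ 2n}$. Finally,
\[
R\circ A=A\circ h^{\circ n}\circ\sigma=f^{\circ n}\circ A\circ\sigma .
\]
This gives the remaining claims, because near $\gamma$ the Schwarz reflection is $A\circ\sigma\circ A\inv$.

2. On $\gamma$, the rational map $R\circ g$ agrees with $g^{\circ(2n+1)}$. Its second iterate therefore agrees with $f^{\circ(2n+1)}$ on $\gamma$, hence everywhere.
\end{proof}

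\subsection{Curves That Are Not Circles}
We turn to the first half of Question~4.

\begin{theo}\label{theo:degree}
Suppose that $f$ is not a Latt\`es map, and that it has an invariant analytic Jordan curve $\gamma$ that meets $J(f)$ and is not a circle. Then:
\begin{enumerate}
\item each side of $\gamma$ has $\mu_f$-measure $1/2$;
\item $f$ is not a polynomial;
\item the degree $d$ has an odd divisor $a$ with $3\leq a\leq\sqrt d$.
\end{enumerate}
In particular, $d\geq9$, and $d$ is neither a prime nor a power of $2$. The value $d=9$ occurs.
\end{theo}
\begin{proof}
Since $\gamma$ is not a circle, $\deg A=2j+1$ with $j\geq1$. The first claim follows from Proposition~\ref{prop:factor} and Lemma~\ref{lem:half}.

If $f$ is a polynomial, then $f^{\circ n}=A\circ B$ shows that $A\inv(\infty)$ is a single point, which is critical for $A$. So it is not in $\Rh$, and $\infty\notin\gamma$. By Lemma~\ref{lem:half}, $\infty$ then has a preimage in each half-plane, a contradiction.

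For the third claim, note that $K_0=\C(x)\neq\C(A)$. By Proposition~\ref{prop:factor}, $K_1\neq K_0$. Write $K_1=\C(A,h)=\C(P)$ and $a=\deg P$. Then $a>1$, and $a$ divides both $\deg A$ and $d$, so $a$ is odd. Since $h$ is real, $\C(\overline P)=\C(\overline A,h)$. The fields $\C(P)$ and $\C(\overline P)$ both contain $\C(h)$, and together they generate $\C(x)$ by \eqref{eq:birational}. Hence
\[
a=[\C(x):\C(P)]\leq[\C(\overline P):\C(h)]=d/a .
\]

It remains to give an example of degree $9$. It is of the elliptic type used in \cite{Mu}. Let $\wp$ and $\wp_1$ be the Weierstrass functions of the lattices
\[
\Lambda=\Z+i\Z,\qquad \Lambda_1=\Lambda+\Z\,\tfrac{1+i}3 .
\]
There are rational maps $A_1$ and $B_1$ of degree $3$ with $A_1(\wp(u))=\wp_1(u)$ and $B_1(\wp_1(u))=\wp(3u)$. The reflection $u\mapsto\overline u+i/2$ descends under $\wp$ to an antiholomorphic involution of the sphere. Its fixed circle is $C=\wp(\R+i/4)$, and $B_1\circ A_1$ maps $C$ onto itself as a covering of degree~$3$.

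The imaginary parts of the points of $\Lambda_1$ lie in $\frac13\Z$, and $\Lambda_1\cap\R=\Z$. So $t\mapsto\wp_1(t+i/4)$ is an injective immersion of $\R/\Z$, and $\gamma=A_1(C)$ is an analytic Jordan curve. If it were a circle, then $\wp_1(\overline u+i/2)$ would be the reflection of $\wp_1(u)$ in that circle, and $\Lambda_1$ would be invariant under $\sigma$. This is not so, since $(1-i)/3\notin\Lambda_1$.

Choose a M\"obius map $M$ preserving $C$ such that $M\circ B_1\circ A_1$ has an attracting fixed point on $C$. Then $f=A_1\circ M\circ B_1$ has degree $9$. It has an attracting fixed point, so it is not a Latt\`es map. It maps $\gamma$ onto itself with degree $3$, so $\gamma$ meets $J(f)$ by Proposition~\ref{prop:fatou}.
\end{proof}

\subsection{Finiteness}
Call $f$ \emph{special} if it is a Latt\`es map, or is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial up to sign. Pakovich \cite{P2} proved the following. If $f$ is not special, the non-constant rational maps commuting with $f$ fall into finitely many classes, where $X$ and $Y$ are in the same class if $X\circ f^{\circ l}=Y\circ f^{\circ m}$ for some $l,m\geq0$. We use this to finish the answer to Question~4.

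\begin{theo}
If $f$ is not special, only finitely many invariant analytic Jordan curves meet $J(f)$.
\end{theo}
\begin{proof}
For such a curve $\gamma_i$, let $A_i$, $B_i$, $h_i$, $n_i$ and $R_i$ be as in Theorem~\ref{theo:root} and its proof. Fix one curve $\gamma_0$. The rational maps $R_0\circ R_i$ commute with $f$. So it suffices to prove that $\gamma_1=\gamma_2$ whenever $R_0\circ R_1$ and $R_0\circ R_2$ are in the same class.

Compose the relation between these two maps on the left with $R_0$. Since $R_0\circ R_0$ is an iterate of $f$, we obtain
\[
R_1\circ f^{\circ l}=R_2\circ f^{\circ m}
\]
for some $l,m\geq0$. Comparing degrees gives $n_1+l=n_2+m$. On $\gamma_2$ the right side equals $f^{\circ(n_2+m)}$. Therefore $R_1(w)=f^{\circ n_1}(w)$ for every $w\in f^{\circ l}(\gamma_2)$.

With $x=B_1(w)$, this reads $A_1(\overline x)=A_1(x)$. Applying $B_1$ shows that $h_1^{\circ n_1}(x)\in\Rh$, and so
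\[
f^{\circ 2n_1}(w)=A_1\bigl(h_1^{\circ n_1}(x)\bigr)\in\gamma_1 .
\]
These points also lie in $\gamma_2$, and there are infinitely many of them. Two analytic Jordan curves with infinite intersection are equal.
\end{proof}

\end{document}
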